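\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\Sol}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\e}{\mathsf e}

\begin{document}
\title[Keller--Segel at critical mass in bounded domains]{Long-time dynamics of the Keller--Segel system at critical mass in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Keller--Segel system
\begin{equation}\tag{$\ast$}
u_t=\nabla\cdot(\nabla u-u\nabla v),\qquad -\Delta v=u\qquad\text{in }\Omega,
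\end{equation}
in an arbitrary smooth bounded planar domain, with no flux for $u$ and $v=0$ on $\partial\Omega$, at the critical mass $8\pi$. We prove that the long-time behaviour depends only on the domain. If a steady state exists, every solution converges to it. Otherwise every solution blows up in infinite time, as a single bubble at the maximum point $p$ of the Robin function. The Chang--Chen--Lin constant then satisfies $A(p)\le0$, and if $A(p)<0$,
\[
\|u(t)\|_{L^\infty}=8\exp\Big(\sqrt{\tfrac{8}{\pi}|A(p)|\,t}+2-\tfrac1\pi B(p)+o(1)\Big),
\]
where $B(p)$ is a second constant of the domain. No symmetry or smallness is assumed. This extends the law found by Kavallaris and Souplet for radial solutions in a disk.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the parabolic-elliptic Keller--Segel system
\begin{equation}\label{ks}
\left\{\begin{aligned}
&u_t=\nabla\cdot(\nabla u-u\nabla v),\quad -\Delta v=u&&\text{in }\Omega\times(0,T),\\
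&\partial_\nu u-u\,\partial_\nu v=0,\quad v=0&&\text{on }\partial\Omega\times(0,T),\\
&u(\cdot,0)=u_0\ge0,
\end{aligned}\right.
\end{equation}
where $\Omega\subset\R^2$ is a smooth, bounded, connected open set and $u_0\in C(\overline\Omega)$. Here $u$ is the density of cells that diffuse and climb the gradient of a chemical $v$ which they emit \cite{KS}. Under the name Smoluchowski--Poisson, the same equations describe self-gravitating Brownian particles in a container \cite{SC}.

The mass $M=\int_\Omega u$ is constant in time. Steady states are the solutions of the mean field equation
\begin{equation}\label{mf}
-\Delta v=u=\frac{Me^v}{\int_\Omega e^v}\quad\text{in }\Omega,\qquad v=0\quad\text{on }\partial\Omega .
\end{equation}
In the whole plane the steady states are the translates of the bubbles
\[
U_\lambda(x)=\frac1{\lambda^2}U\Big(\frac x\lambda\Big),\qquad U(x)=\frac8{(1+|x|^2)^2}.
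\]
They have mass $8\pi$, the value singled out by the identity $\frac d{dt}\int_{\R^2}u|x|^2=4M-\frac{M^2}{2\pi}$.

For $M<8\pi$ the solutions of \eqref{ks} are global and bounded, while for $M>8\pi$ they may blow up in finite time \cite{Su1}. Finite time blow-up with a precise rate was constructed in \cite{HV,RS,CGMN}, and at several points of the plane by Buseghin, D\'avila, del Pino and Musso \cite{BDPM}.

For $M=8\pi$ in the whole plane, solutions with finite second moment concentrate in infinite time \cite{BCM}. Examples with $\lambda\approx c(\log t)^{-1/2}$ were built in \cite{GM,DPDMW}, and Buseghin and Collot \cite{BC} recently proved that the logarithmic rate is universal.

Less is known for $M=8\pi$ in a bounded domain. In the unit disk, radial solutions concentrate at the origin \cite{BKLN}. Kavallaris and Souplet \cite{KaSo}, confirming a prediction of \cite{SC}, proved for radial solutions that
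\begin{equation}\label{disk}
\|u(t)\|_{L^\infty}=8\,e^{5/2+2\sqrt{2t}}\,(1+o(1)),
\end{equation}
with an explicit error term. Their proof compares cumulative masses and needs radial symmetry. For general domains there is a qualitative theory, due to Ohtsuka, Senba and Suzuki \cite{OSS} and to Suzuki \cite{Su2}: the Dirac mass formed by an unbounded solution stays away from the boundary and follows the gradient flow of the Robin function. To our knowledge three questions have remained open. Can a solution concentrate although a steady state exists? Which critical point is selected? What is the rate, even for nonradial solutions in a disk?

Our aim is to answer them. Write the Dirichlet Green function and the Robin function as
\[
G(x,y)=\frac1{2\pi}\log\frac1{|x-y|}+H(x,y),\qquad R(x)=H(x,x),
\]
and set $W_\xi=e^{8\pi(G(\cdot,\xi)-R(\xi))}$. At a critical point $p$ of $R$ let
\begin{equation}\label{defA}
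A(p)=\lim_{\rho\to0}\Big(\int_{\Omega\setminus B_\rho(p)}W_p\,dx-\frac\pi{\rho^2}\Big).
\end{equation}
Following \cite{CLMP}, $\Omega$ is of the \emph{first kind} if \eqref{mf} has no solution with $M=8\pi$, and of the \emph{second kind} otherwise. We use the following elliptic result of Chang, Chen and Lin \cite{CCL} and Bartolucci and Lin \cite{BL}; see also the summary in \cite{BM}.

\begin{theoremA}
For $M=8\pi$, problem \eqref{mf} has at most one solution. If $R$ has a critical point $p$ with $A(p)\le0$, then $p$ is the unique maximum point of $R$, it is nondegenerate, and $\Omega$ is of the first kind.
\end{theoremA}

One more constant is needed. Let $\psi_p$ solve
\[
\Delta\psi_p+8\pi\nabla G(\cdot,p)\cdot\nabla\psi_p=-4\ \text{ in }\Omega\setminus\{p\},\qquad\partial_\nu\psi_p=0\ \text{ on }\partial\Omega,\qquad\psi_p(p)=0
\]
(see Proposition \ref{outer}), and put
\begin{equation}\label{defB}
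B(p)=\lim_{\rho\to0}\Big(\int_{\Omega\setminus B_\rho(p)}W_p\psi_p\,dx-\pi\log\frac1{\rho^2}\Big).
\end{equation}

\begin{theorem}\label{main}
Let $u$ be any solution of \eqref{ks} with mass $8\pi$. Then $u$ is global, and the following holds as $t\to\infty$.
\begin{enumerate}
\item[(i)] If $\Omega$ is of the second kind, $u(t)$ converges uniformly to the steady state.
\item[(ii)] If $\Omega$ is of the first kind and $p$ is the maximum point of $R$, then $A(p)\le0$ and there is $\lambda_*(t)\to0$ such that
\begin{equation}\label{profile}
\sup_{x\in\Omega}\Big|\lambda_*^2(t)\,u(x,t)-U\Big(\frac{x-p}{\lambda_*(t)}\Big)\Big|\to0 .
\end{equation}
If $A(p)<0$, then
\begin{equation}\label{rate}
\log\frac1{\lambda_*^2(t)}=\sqrt{\frac{8|A(p)|}\pi\,t}+2-\frac{B(p)}\pi+o(1).
\end{equation}
If $A(p)=0$, then $\log\lambda_*(t)=o(\sqrt t)$.
\end{enumerate}
\end{theorem}

In the unit disk $W_0=|x|^{-4}$ and $\psi_0=|x|^2-\frac12|x|^4$. Hence $A(0)=-\pi$ and $B(0)=-\pi/2$, and \eqref{disk} holds for all solutions of mass $8\pi$, radial or not. We do not determine the exact rate in the borderline case $A(p)=0$.

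The plan of the proof comes from \cite{BDPM}, which builds on \cite{DPDMW}. There the tail of the bubble is described by a linear equation with drift $4x/|x|^2$, and the scale $\lambda$ is fixed by the mass and the second moment of the error. This leads to a nonlocal equation containing $\int\frac{\lambda\dot\lambda(s)}{t-s}\,ds$. In \cite{BDPM} these ideas produce particular solutions. We use them in adjoint form, as a choice of test functions, so that they apply to every solution. Three difficulties arise.
\begin{itemize}
\item The solution is not known to be a small perturbation of a bubble, so a linear inner theory cannot be used. We replace it by a nonlinear estimate (Section \ref{sec:inner}). The quantity $v_{zz}-\frac12v_z^2$ is classically known to be holomorphic for the Liouville equation, see for instance \cite{CW}. For \eqref{ks}, its $\bar z$-derivative is the flux of cells.
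\item The second moment must be adapted to the domain and to a moving centre. The right weight solves an adjoint outer problem (Section \ref{sec:outer}), and the resulting moment $I$ obeys $\dot I\approx32A\lambda^2$.
\item The moment equations control only time averages of $\lambda^2$. To obtain $\lambda$ pointwise we derive an integrated form of the nonlocal equation of \cite{BDPM},
\[
\lambda^2(t)\log\frac{\sigma}{\lambda^2(t)}+\int_{t-\tau}^t\frac{\lambda^2(s)}{\sigma+t-s}\,ds\approx\frac{I}{8\pi},\qquad\lambda^2\ll\sigma\ll\tau\ll1,
\]
and invert it using the positivity of its resolvent (Section \ref{sec:nonlocal}).
\end{itemize}
Global existence and Lemmas \ref{alt} and \ref{centre} are in the spirit of \cite{OSS,Su2}. We include their short proofs and claim no novelty for them.

\section{Concentration and the first approximation}

From now on $M=8\pi$ and $u$ is extended by zero outside $\Omega$. Constants $C,c>0$ may depend on $\Omega$ and on the solution, but not on $t$. We write $\iint k\,uu$ for $\iint k(x,y)u(x)u(y)\,dx\,dy$.

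\subsection{Preliminaries}
We recall some standard facts \cite{BHN,Su1}. The maximal solution is smooth and positive on $\overline\Omega\times(0,T)$. If $\int u\log u$ stays bounded as $t\to T$, then $T=\infty$ and $u$ is bounded in $C^{1/2}(\overline\Omega)$ for $t\ge1$. Duhamel's formula for the Neumann heat semigroup, together with $|\nabla_xG|\le C/|x-y|$, gives a constant $c_0>0$ such that for $K\ge1$
\begin{equation}\label{smooth}
\|u(t')\|_2^2\le K,\quad\tfrac{c_0}2\le K(t-t')\le c_0\quad\Longrightarrow\quad\|u(t)\|_\infty\le CK,\quad[u(t)]_{C^{1/2}}\le CK^{5/4}.
\end{equation}

The free energy is
\[
F(u)=\HH(u)-\frac12\iint H\,uu,\qquad\HH(u)=\int u\log u+\frac1{4\pi}\iint\log|x-y|\,uu .
\]
It satisfies $\frac d{dt}F(u)=-\D$, where $\D=\int_\Omega|\nabla u-u\nabla v|^2/u$. At mass $8\pi$ the functional $\HH$ is scale invariant, and it is bounded below by the logarithmic Hardy--Littlewood--Sobolev inequality \cite{CL}. Since $\frac1{2\pi}\log|x-y|\le H(x,y)\le C$, the function $\D$ is integrable near $T$. By the Cauchy--Schwarz inequality,
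\begin{equation}\label{cont}
\Big|\int(u(t)-u(s))\varphi\Big|\le C\|\nabla\varphi\|_\infty|t-s|^{1/2}\Big|\int_s^t\D\Big|^{1/2}.
\end{equation}

We also use the symmetrization of Senba and Suzuki \cite{SS}, given in \cite{Su2} for the Dirichlet Green function. If $\phi\in C^2(\overline\Omega)$ and $\partial_\nu\phi=0$, then
\begin{equation}\label{sym}
\int u_t\phi=\int u\Delta\phi+\frac12\iint\rho_\phi\,uu,\qquad\rho_\phi=\nabla\phi(x)\cdot\nabla_xG+\nabla\phi(y)\cdot\nabla_yG,\qquad|\rho_\phi|\le C\|\phi\|_{C^2}.
\end{equation}

\begin{lemma}\label{L2}
There is $\epsilon_0>0$ such that, if $K\ge1$ and $\int(u-K)_+\le\epsilon_0$ at some time, then at that time
\[
\|u\|_2^2+\int_\Omega\frac{|\nabla u|^2}u\le C(K+\D).
\]
\end{lemma}
\begin{proof}
Writing $u=(u-K)_++\min(u,K)$ we get $\|\nabla v\|_4^2\le C\|u\|_{4/3}^2\le C(\epsilon_0\|u\|_2+K^{1/2})$. Hence
\[
\int_\Omega\frac{|\nabla u|^2}u\le2\D+2\|u\|_2\|\nabla v\|_4^2\le2\D+C\epsilon_0\|u\|_2^2+CK^{1/2}\|u\|_2 .
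\]
The embedding $W^{1,1}\subset L^2$ gives $\|u\|_2^2\le C(1+\int_\Omega|\nabla u|^2/u)$. For small $\epsilon_0$ the claim follows.
\end{proof}

We say that $u$ \emph{concentrates} if every weak limit point of $u(t)$ as $t\to T$ is of the form $8\pi\delta_x$ with $x\in\Omega$.

\begin{lemma}\label{alt}
Either $u$ concentrates, or $T=\infty$ and $u(t)$ converges uniformly to a steady state.
\end{lemma}
\begin{proof}
The set $\omega$ of limit points, as measures on $\overline\Omega$, is compact and connected. It contains no $8\pi\delta_{x_0}$ with $x_0\in\partial\Omega$. Indeed $H(x,y)\to-\infty$ as $x,y\to x_0$, so $F$ would tend to $+\infty$ along a sequence.

Suppose $u(t_j)\rightharpoonup\mu$ and $\mu$ is not a single Dirac mass. We claim that $\int u(t_j)\log_+u(t_j)$ is bounded. There are $\epsilon\in(0,1)$ and $M'<8\pi$ such that, for large $j$, every disk of radius $\epsilon$ carries mass at most $M'$. Fix $\gamma\in(M'/4\pi,2)$. Young's inequality gives
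\[
\gamma\,u(y)\log\frac1{|x-y|}\le u(y)\log_+u(y)+|x-y|^{-\gamma}.
\]
Multiply by $u(x)$ and integrate over $|x-y|<\epsilon$. This yields $\frac12\iint G\,uu\le\frac{M'}{4\pi\gamma}\int u\log_+u+C$. Since $F$ is bounded above, the claim follows.

If $T<\infty$, then $\omega$ is a single point by \eqref{cont}. By the claim and the continuation criterion, it is a Dirac mass.

Let $T=\infty$ and let $\mu\in\omega$ be as above. By \eqref{cont} we may shift the $t_j$ so that $\D(t_j)\to0$. The claim and Lemma \ref{L2} bound $\sqrt{u(t_j)}$ in $H^1(\Omega)$. Passing to the limit gives $\nabla\mu=\mu\nabla v$, so $\mu$ is the steady state, which is unique by Theorem A. By connectedness, $\omega$ consists either of Dirac masses or of the steady state alone. In the second case the entropy is bounded, and the convergence is uniform.
\end{proof}

\subsection{The parameters $\xi$ and $\lambda$}
Assume from now on that $u$ concentrates, and consider only times close to $T$. The points $x$ with $8\pi\delta_x\in\omega$ form a compact subset of $\Omega$. Let $\K\subset\Omega$ be a compact neighbourhood of it. For $\xi\in\K$ write
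\[
r=|x-\xi|,\qquad b=b(\xi)=8\pi\nabla_xH(\xi,\xi)=4\pi\nabla R(\xi).
\]
Fix $r_0>0$ so small that, for all $\xi\in\K$, we have $B_{4r_0}(\xi)\subset\Omega$, $4r_0|b|\le1$, and $|\nabla G(\cdot,\xi)|\ge(4\pi r)^{-1}$ in $B_{2r_0}(\xi)$. Let $\chi=\chi(r)$ be a smooth cut-off, equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$.

A Lipschitz curve $\xi(t)\in\K$ is an \emph{admissible centre} if
\begin{equation}\label{adm}
V:=\int u\,r^2\to0,\qquad\Big|\int u\,(x-\xi)\Big|\le CV,\qquad|b|+|\dot\xi|\le C(\sqrt\D+V).
\end{equation}

\begin{lemma}\label{centre}
Let $\Xi\in C_c^\infty(\Omega;\R^2)$ equal $x$ within distance $3r_0$ of $\K$. Then $\xi=\frac1{8\pi}\int u\,\Xi$ is an admissible centre, and $\dot\xi=b+O(V)$.
\end{lemma}
\begin{proof}
The first two conditions are immediate, and $|\dot\xi|\le C\sqrt\D$. By \eqref{sym}, $8\pi\dot\xi=\iint k\,uu$ with a bounded kernel $k$ that equals $\frac12(\nabla_xH+\nabla_yH)$ near $(\xi,\xi)$. Expand $k$ to first order at $(\xi,\xi)$ and use the second condition in \eqref{adm}. This gives $8\pi\dot\xi=32\pi^2\nabla R(\xi)+O(V)$, and the third condition follows.
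\end{proof}

Given an admissible centre, define
\begin{equation}\label{lambda}
\lambda^2=\exp\Big(\frac1{8\pi}\int u\log r^2\Big),\qquad\eta=\min\{1,V(1+\D)\}^{1/48}.
\end{equation}
Jensen's inequality gives $\lambda^2\le V/8\pi$. In computations at a fixed time we put the origin at $\xi$. The next result is proved in Section \ref{sec:inner}.

\begin{proposition}\label{inner}
For any admissible centre,
\[
\int_{\R^2}|u-U_\lambda|\,|x|\,dx\le C\sqrt V\,\eta,\qquad\|u-U_\lambda\|_{L^1(\R^2)}\le C\big(\sqrt V\eta/\lambda\big)^{2/3}.
\]
\end{proposition}

\section{The inner-outer system}

\subsection{Choice of the test functions}
Away from the bubble, $u$ nearly solves a linear equation whose adjoint operator is
\[
\LL_\xi\phi=\Delta\phi+8\pi\nabla G(\cdot,\xi)\cdot\nabla\phi=W_\xi^{-1}\nabla\cdot(W_\xi\nabla\phi).
\]
Its singular part is $\LL^0=\Delta-4\frac x{|x|^2}\cdot\nabla$. Conjugating $\LL^0$ by $r^4$ gives the operator $\Delta_6$ of \cite{BDPM}. Fix $\kappa=1/100$ and set
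\[
\|\phi\|_{k,\gamma}=\sum_{i\le k}\sup_\Omega r^{i-\gamma}|\nabla^i\phi|,\qquad P_f(\rho)=\int_{\Omega\setminus B_\rho(\xi)}W_\xi f,\qquad f_\xi=-4+2\chi\,b\cdot(x-\xi)-\LL_\xi(\chi r^2).
\]
In $B_{r_0}(\xi)$ we have
\begin{equation}\label{fxi}
f_\xi=-16\pi\big(\nabla_xH(x,\xi)-\nabla_xH(\xi,\xi)\big)\cdot(x-\xi),
\end{equation}
so $\|f_\xi\|_{1,2}\le C$. The following is proved in Section \ref{sec:outer}.

\begin{proposition}\label{outer}
Let $\xi\in\K$ and let $f\in C^1(\overline\Omega\setminus\{\xi\})$ satisfy $\|f\|_{1,2}\le C$. There is a unique $\phi=\Sol_\xi f\in C^2(\overline\Omega)$ with $\LL_\xi\phi=f$, $\partial_\nu\phi=0$ and $\phi(\xi)=0$. It satisfies $\|\phi\|_{2,4-\kappa}\le C$ and
\begin{equation}\label{flux}
\frac1{2\pi\rho}\int_{\partial B_\rho(\xi)}\partial_r\phi=-\frac{\rho^3}{2\pi}P_f(\rho)+O(\rho^{4-\kappa}),\qquad\rho\le r_0 .
\end{equation}
The functions $\psi_\xi=\chi r^2+\Sol_\xi f_\xi$ and $\phi_\xi=\Sol_\xi\psi_\xi$ have the following properties.
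\begin{enumerate}
\item[(a)] $\LL_\xi\psi_\xi=-4+2\chi\,b\cdot(x-\xi)$ and $cr^2\le\psi_\xi\le Cr^2$.
\item[(b)] $P_{f_\xi}(\rho)=-4A(\xi)+O(\rho)$ and $P_{\psi_\xi}(\rho)=\pi\log\rho^{-2}+B(\xi)+O(\rho)$. Here $A$ is continuous, $B$ is bounded, and at critical points of $R$ they are given by \eqref{defA} and \eqref{defB}.
\item[(c)] For small $h$ with $\xi+h\in\K$,
\[
|\psi_{\xi+h}-\psi_\xi+2h\cdot(x-\xi)|+|\phi_{\xi+h}-\phi_\xi|\le C|h|r^2+C|h|^2 .
\]
\end{enumerate}
\end{proposition}

\subsection{Mass and second moment}
For $\varphi\in C^2(\R^2)$ with $|\nabla\varphi|\le C|x|$, and a density $w$ of mass $8\pi$, put $\NN_\varphi[w]=\frac12\iint k^0_\varphi\,ww$, where
\[
k^0_\varphi(x,y)=-\frac1{2\pi}\Big[\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2}-\frac{x\cdot\nabla\varphi(x)}{|x|^2}-\frac{y\cdot\nabla\varphi(y)}{|y|^2}\Big].
\]
For $\varphi=|x|^2$ the kernel equals $1/\pi$, so $\NN_\varphi=32\pi$.

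\begin{lemma}\label{N}
Suppose in addition that $|\nabla^i\varphi|\le K|x|^{\gamma-i}$ for $i=1,2$, where $3\le\gamma\le4$. Then
\begin{equation}\label{kbound}
|k^0_\varphi(x,y)|\le CK|x|^{\gamma-3}|y|\qquad\text{for }|y|\le|x|,
\end{equation}
and
\[
\NN_\varphi[u]=4\lambda^2\int_{\R^2}U_\lambda\frac{x\cdot\nabla\varphi}{|x|^2(\lambda^2+|x|^2)}\,dx+O\big(K(V\eta)^{\gamma/2-1}\big).
\]
\end{lemma}
\begin{proof}
For $|y|\le|x|/2$, the bound \eqref{kbound} follows from $\big|\frac{x-y}{|x-y|^2}-\frac x{|x|^2}\big|\le C|y||x|^{-2}$. For $|x|/2\le|y|\le|x|$ it follows from the mean value theorem. Hence $|k^0_\varphi|\le CK(|x||y|)^\theta$ with $\theta=\gamma/2-1\le1$. By H\"older's inequality and Proposition \ref{inner},
\[
|\NN_\varphi[u]-\NN_\varphi[U_\lambda]|\le CK\int|u-U_\lambda||x|^\theta\int(u+U_\lambda)|x|^\theta\le CK(V\eta)^\theta .
\]
The Newtonian potential of $U_\lambda$ has gradient $-4x/(\lambda^2+|x|^2)$. Undoing the symmetrization gives $\NN_\varphi[U_\lambda]=\int U_\lambda\nabla\varphi\cdot\big(\frac{4x}{|x|^2}-\frac{4x}{\lambda^2+|x|^2}\big)$, which is the stated main term.
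\end{proof}

\begin{lemma}\label{moments}
{\rm(i)} If $\|\phi\|_{C^2(\overline\Omega)}\le C$, $\partial_\nu\phi=0$ and $\phi=r^2$ in $B_{r_0}(\xi)$, then
\[
\int u_t\phi=\int u\LL_\xi\phi+32\pi+O(V^{3/2}).
\]
{\rm(ii)} If $\|f\|_{1,2}\le C$ and $P_f(\rho)=\alpha\log\rho^{-2}+\beta+O(\rho)$, then
\[
\int u_t\,\Sol_\xi f=\int uf-8\lambda^2\Big[\alpha\Big(\log\frac1{\lambda^2}-1\Big)+\beta\Big]+O\big(V^{1+\kappa}(1+\D)\big).
\]
\end{lemma}
\begin{proof}
In (ii) write $\phi=\Sol_\xi f$. Since the mass is $8\pi$, in both cases \eqref{sym} reads
\[
\int u_t\phi=\int u\LL_\xi\phi+\frac12\iint k_\phi\,uu,\qquad k_\phi=\rho_\phi-\nabla\phi(x)\cdot\nabla_xG(x,\xi)-\nabla\phi(y)\cdot\nabla_yG(y,\xi).
\]
We estimate $k_\phi$ in three regions, which cover $\Omega\times\Omega$ up to exchanging $x$ and $y$.
\begin{itemize}
\item Let $|x|,|y|\le r_0$. Then $k_\phi-k^0_\phi$ is the sum of $\nabla\phi(x)\cdot(\nabla_xH(x,y)-\nabla_xH(x,\xi))$ and the symmetric term. This is $Q(x,y)+O(|x||y|(|x|+|y|))$, where $Q$ is a bounded bilinear form, and $Q=0$ in case (ii).
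\item Let $|x|\ge r_0$ and $|y|\le r_0/2$. Then $k_\phi=\frac{y\cdot\nabla\phi(y)}{2\pi|y|^2}+O(|y|)$. This is $\frac1\pi+O(|y|)$ in case (i) and $O(|y|)$ in case (ii). In case (ii) also $k^0_{\chi\phi}=O(|y|)$, by \eqref{kbound}.
\item Let $|x|,|y|\ge r_0/2$. Then all the kernels are bounded.
\end{itemize}
Thus, up to $O(|x||y|(|x|+|y|))$, the kernel $k_\phi$ equals $\frac1\pi+Q$ in case (i) and $k^0_{\chi\phi}$ in case (ii). The error integrates to $O(V^{3/2})$, and $Q$ integrates to $O(V^2)$ by \eqref{adm}. This proves (i).

For (ii), apply Lemma \ref{N} to $\chi\phi$ with $\gamma=4-\kappa$. Its error is at most $CV^{1+\kappa}(1+\D)$, because $(1-\frac\kappa2)\frac{49}{48}>1+\kappa$. By \eqref{flux}, the circular mean of $\partial_r(\chi\phi)$ equals $-\frac{r^3}{2\pi}(\alpha\log r^{-2}+\beta)+O(r^{4-\kappa})$ for all $r>0$. Under the probability measure $U_\lambda\,dx/8\pi$, the variable $s=r^2/(\lambda^2+r^2)$ is uniform on $(0,1)$. So the main term of Lemma \ref{N} is
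\[
-16\lambda^2\int_0^1s\Big[\alpha\Big(\log\frac1{\lambda^2}-\log\frac s{1-s}\Big)+\beta\Big]ds+O(\lambda^{3-\kappa}).
\]
Since $\int_0^1s\log\frac s{1-s}\,ds=\frac12$, we obtain (ii).
\end{proof}

\subsection{The reduced system}
Given an admissible centre, set
\[
I=\int u\psi_\xi,\qquad J=\int u\phi_\xi,\qquad\e=|b|+|\dot\xi|+I^\kappa(1+\D).
\]
Then $cV\le I\le CV$ and $|J|\le CI$.

\begin{proposition}\label{system}
We have $V(t)\le Ce^{C|t-s|}V(s)$ for all $s,t$ close to $T$. Moreover $I$ and $J$ are locally Lipschitz, and almost everywhere
\begin{align}
\dot I&=32A(\xi)\lambda^2+O(I\e),\label{I}\\
\dot J&=I-8\pi\lambda^2\Big(\log\frac1{\lambda^2}-1+\frac{B(\xi)}\pi\Big)+O(I\e).\label{J}
\end{align}
\end{proposition}
\begin{proof}
Let $\vartheta=\chi r^2+(1-\chi)r_0^2$, which is comparable to $r^2$. Then $\LL_\xi\vartheta=-4+2b\cdot(x-\xi)+O(r^2)$ and $\nabla_\xi\vartheta=-2(x-\xi)+O(r^2)$. Lemma \ref{moments}(i) and \eqref{adm} give $|\frac d{dt}\int u\vartheta|\le CV$. This proves the first claim.

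By Proposition \ref{outer}(c) and \eqref{adm}, the motion of $\xi$ contributes $O(|\dot\xi|V)$ to $\dot I$ and to $\dot J$. Add Lemma \ref{moments}(i) for $\chi r^2$ to Lemma \ref{moments}(ii) for $f_\xi$. Since $\int u\LL_\xi\psi_\xi=-32\pi+O(|b|V)$, the terms $32\pi$ cancel and \eqref{I} follows. Equation \eqref{J} is Lemma \ref{moments}(ii) for $f=\psi_\xi$.
\end{proof}

\section{Proof of Theorem \ref{main}}

By Lemma \ref{alt} it is enough to study a solution that concentrates. We show that it is global, that $\Omega$ is then of the first kind, and that the conclusions of (ii) hold. This gives both (i) and (ii).

If $T<\infty$, Proposition \ref{system} bounds $V$ from below, contradicting $V\to0$. Hence $T=\infty$.

\subsection{The averaged law}
Take any admissible centre and set
\[
L=\log\frac1I\to\infty,\qquad m=\frac{\lambda^2}I\le C .
\]
Note that $\int_t^{t+1}\e\to0$ by \eqref{adm}. Equations \eqref{I} and \eqref{J} become
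\begin{align}
\dot L&=-32A(\xi)\,m+O(\e),\label{L}\\
\frac d{dt}\frac JI&=\frac JI\dot L+1-8\pi m\Big(L+\log\frac1m-1+\frac{B(\xi)}\pi\Big)+O(\e).\label{JI}
\end{align}
Since $m|\log m|\le m\log L+CL^{-1/2}$, they imply
\[
8\pi(1+o(1))Lm=1+o(1)-\frac d{dt}\frac JI+O(\e).
\]
Fix $\Theta\ge1+4\sup|J/I|$ and integrate over $[t,t+\Theta]$. On this interval $L$ varies by $O(1)$, by Proposition \ref{system}. Hence for large $t$
\begin{equation}\label{avg}
\frac c{L(t)}\le\int_t^{t+\Theta}m\le\frac C{L(t)} .
\end{equation}
Together with \eqref{L}, this gives
\begin{equation}\label{slow}
I(s)/I(t)\to1\quad\text{as }t\to\infty,\text{ uniformly for }|s-t|\le\Theta .
\end{equation}

\subsection{The choice of the blow-up point}
Take the centre of Lemma \ref{centre}. The function $b(\xi(t))$ is Lipschitz and $\int_t^{t+1}|b|\to0$. So the limit set $\Sigma$ of $\xi(t)$ is a compact connected set of critical points of $R$.

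Suppose that $A>0$ on $\Sigma$. Put $L_j=L(j\Theta)$ and $\epsilon_j^2=\int_{j\Theta}^{(j+1)\Theta}\D$, so that $\sum\epsilon_j^2<\infty$. The integral of $\e$ over the same interval is at most $C\epsilon_j+Ce^{-\kappa L_j}$. For large $j$, \eqref{L} and \eqref{avg} give
\[
L_{j+1}\le L_j-\frac c{L_j}+C\epsilon_j .
\]
Now $\sum_{i\le j}\epsilon_i=o(\sqrt j)$, so $L_j=o(\sqrt j)$. Therefore $j^{-1/2}\sum_{i\le j}L_i^{-1}\to\infty$, and summing the inequality gives $L_j\to-\infty$. This is a contradiction.

Hence $\Sigma$ contains a point $p$ with $A(p)\le0$. By Theorem A, $\Omega$ is of the first kind and $p$ is the unique maximum point of $R$. It is nondegenerate, hence an isolated critical point, and so $\xi(t)\to p$.

Lemma \ref{centre} now gives $\frac d{dt}|\xi-p|\le-c|\xi-p|+CI$. By \eqref{slow}, $I$ decays more slowly than any exponential, and we conclude that $|\xi-p|\le CI$. It follows that the constant curve $p$ is itself an admissible centre.

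\emph{In the rest of this section and in Section \ref{sec:nonlocal} we take $\xi\equiv p$.} All quantities refer to this centre. In particular $\e=I^\kappa(1+\D)$, $A=A(p)\le0$ and $B=B(p)$.

\subsection{The rate}
Define
\[
\G=\{t:\ \D\le I^{-1+1/400}\},\qquad\lambda_*^2=\frac I{8\pi L}.
\]
The next result is proved in Section \ref{sec:nonlocal}.

\begin{proposition}\label{point}
As $t\to\infty$ we have $J=o(I)$ and
\begin{equation}\label{bad}
\big|[t-1,t+1]\setminus\G\big|\le CI(t)^{1+1/400}.
\end{equation}
Moreover $\lambda(t)/\lambda_*(t)\to1$ as $t\to\infty$ in $\G$.
\end{proposition}

Let $\e'=\e+\mathbf 1_{\G^c}$, so that $\int_t^{t+1}\e'\le CI(t)^\kappa$. On $\G$ we have $m=(1+o(1))/(8\pi L)$. Thus \eqref{L} becomes
\[
\dot L=\frac{4|A|}{\pi L}+o(1/L)+O(\e'),\qquad\text{whence}\qquad L^2=\Big(\frac{8|A|}\pi+o(1)\Big)t .
\]
For $A=0$ this gives $\log\lambda_*=o(\sqrt t)$.

Let $A<0$. Then $L\e'$ is integrable at infinity. Put $X=L+\log(8\pi L)-1+B/\pi$. By Proposition \ref{point}, equation \eqref{JI} reads
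\[
8\pi mX=1-\frac d{dt}\frac JI+o(1/L)+O(L\e').
\]
Since $(X-1)\dot X=X\dot L+o(1)|\dot L|$, multiplying \eqref{L} by $X$ gives
\[
(X-1)\dot X=\frac{4|A|}\pi\Big(1-\frac d{dt}\frac JI\Big)+o(1/L)+O(L\e').
\]
We integrate and find $(X-1)^2=8|A|t/\pi+o(\sqrt t)$. That is, $X=1+\sqrt{8|A|t/\pi}+o(1)$. As $\log\lambda_*^{-2}=X+1-B/\pi$, this is \eqref{rate}.

\subsection{The profile}
Let $t'\to\infty$ in $\G$. Then $\sqrt V\eta/\lambda\le C\sqrt L\,\eta\to0$, so $\|u(t')-U_{\lambda(t')}\|_1\to0$ by Proposition \ref{inner}. Also $\D(t')\le\lambda_*^{-2}(t')$. Lemma \ref{L2} with $K=8\lambda^{-2}(t')$ gives $\|u(t')\|_2^2\le C_1\lambda_*^{-2}(t')$.

Given a large time $t$, put $K=2C_1\lambda_*^{-2}(t)$. By \eqref{bad} there is $t'\in\G$ with $c_0/2\le K(t-t')\le c_0$. By \eqref{smooth}, the functions $\lambda_*^2u(p+\lambda_*\,\cdot\,,t)$ are bounded in $C^{1/2}$ on the rescaled domains. By \eqref{cont} and the $L^1$ estimate at time $t'$, they converge to $U$ in distributions. Their mass equals that of $U$, so no mass escapes to infinity. With the H\"older bound, this gives \eqref{profile}. \qed

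\section{The nonlocal equation for $\lambda$}\label{sec:nonlocal}

In this section we prove Proposition \ref{point}. The origin is at $p$.

\subsection{The outer mass}
Let $\phi=-\Sol_p(r^3)$ and $Z=\int u\phi$. By the strong maximum principle and Hopf's lemma, $\phi>0$ away from $p$. Also $\phi\le Cr^3$. Lemma \ref{moments}(ii) with $\alpha=0$, together with \eqref{L}, gives
\[
\frac d{dt}\frac ZI\le-c\,\frac ZI+C(m+\e).
\]
Since $\int_t^{t+1}(m+\e)\to0$, we get $Z=o(I)$. Hence
\begin{equation}\label{tail}
\int_{r>\rho}u=o(I)\qquad\text{for every fixed }\rho>0 .
\end{equation}
As $|\phi_p|\le Cr^{4-\kappa}$, it follows that $J=o(I)$.

\subsection{Decay of the free energy}
In $[t-\Theta,t]$, the set where $\D>L^2$ has measure $O(L^{-2})$. By \eqref{avg} and $m\le C$, this interval therefore contains a time $t'$ with $m\ge c/L$ and $\D\le L^2$.

At that time let $\hat u=\lambda^2u(\lambda\,\cdot)$ and $d=\hat u-U$. Since $\sqrt V\eta/\lambda\le C\sqrt L\,(IL^2)^{1/48}$, Proposition \ref{inner} and Lemma \ref{L2} give
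\[
\int|d|(1+|x|)\le I^{1/100},\qquad\|\hat u\|_2\le C .
\]
For $a,a'\ge0$ we have
\[
|a\log a-a'\log a'|\le C|a-a'|^{9/10}+C|a-a'|(a+a')^{1/2}.
\]
By H\"older's inequality, the entropies of $\hat u$ and $U$ differ by at most $CI^{1/200}$. The interaction terms differ by at most $CI^{1/100}$, because $\int|\log|x-y||\,(\hat u+U)(y)\,dy\le C(1+|x|)$. So $|\HH(u)-\HH(U)|\le CI^{1/200}$.

Next, $H(x,y)=R(p)+O(|x|+|y|)$ for $|x|\le r_0$. The region $|x|>r_0$ carries mass $O(I)$, and $\int|H(x,y)|u(y)\,dy\le CL$ because $\|u\|_2\le C/\lambda$. Thus $\iint H\,uu=64\pi^2R(p)+O(\sqrt I)$.

We have shown that $|F(u(t'))-F_*|\le CI^{1/200}$, where $F_*=\HH(U)-32\pi^2R(p)$. Since $F$ is monotone, it converges to $F_*$, and
\[
\int_t^\infty\D\le CI(t)^{1/200}.
\]
Chebyshev's inequality and \eqref{slow} give \eqref{bad}. Note also that
\begin{equation}\label{etaG}
\eta\le CI^\varepsilon\quad\text{on }\G,\qquad\varepsilon:=\frac1{48\cdot400}.
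\end{equation}

\subsection{Derivation of the equation}
For $0<\sigma\le2$ define
\[
\varphi_\sigma=4\sigma\big(1-\chi e^{-r^2/4\sigma}\big),\qquad Y(\sigma,t)=\int u\varphi_\sigma\le CI .
\]
A direct computation shows that $\partial_\sigma\varphi_\sigma-\LL^0\varphi_\sigma-4$ vanishes in $B_{r_0}$ and is bounded elsewhere. Moreover
\[
\partial_tY=\int u\LL^0\varphi_\sigma+\NN_{\varphi_\sigma}[u]+\iint\nabla\varphi_\sigma(x)\cdot\nabla_xH(x,y)\,uu .
\]
The last term is $O(I)$, because $|\nabla\varphi_\sigma|\le C|x|$ and $\nabla_xH(p,p)=0$. The function $\varphi_\sigma-r^2$ satisfies the hypotheses of Lemma \ref{N} with $\gamma=4$ and $K=C/\sigma$. Its radial derivative is $-r^3/2\sigma+O(r^{7/2}\sigma^{-5/4})$. Therefore
\begin{equation}\label{transport}
(\partial_t-\partial_\sigma)Y=-\frac{8\pi\lambda^2}\sigma+O\Big(I+\frac I\sigma\Big[\eta+\Big(\frac I\sigma\Big)^{1/4}\Big]\Big).
\end{equation}

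Fix $\tau\in(0,1)$ and let $t_*\to\infty$. Put
\[
I_*=I(t_*),\quad L_*=L(t_*),\quad\sigma_0=I_*^{1-\varepsilon},\quad N=\varepsilon L_*,\quad t_0=t_*-\tau,\quad f(s)=\frac{Y(\sigma_0,t_0+s)}{I_*}.
\]
Below, $o(1)$ is uniform on the time interval $[t_0,t_*]$, where $I/I_*\to1$ by \eqref{slow}.

Since $\varphi_{\sigma_0}\le C\sqrt{\sigma_0}\,r$, Proposition \ref{inner} and \eqref{etaG} show that at times in $\G$
\[
Y(\sigma_0,\cdot)=\int U_\lambda\varphi_{\sigma_0}+O(I_*^{1+\varepsilon/2})=8\pi\lambda^2\Big(N+\log\frac1m+O(1)\Big)+o(I_*).
\]
As $Y\le CI_*$ and $m\le C$, this first gives $m\le C/N$, and then
\begin{equation}\label{static}
8\pi N\lambda^2(t_0+s)=I_*\big(f(s)+o(1)\big)\qquad\text{if }t_0+s\in\G .
\end{equation}

Now integrate \eqref{transport} along the segment from $(\sigma_0+s,t_0)$ to $(\sigma_0,t_0+s)$. By \eqref{bad}, times outside $\G$ contribute $O(I_*^{2+1/400}/\sigma_0)=o(I_*)$ to the terms containing $1/\sigma$. The remaining errors are
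\[
O(\tau I_*)+O\big(L_*I_*^{1+\varepsilon}+I_*^{1+\varepsilon/4}\big).
\]
We insert \eqref{static} and use $N^{-1}\int_0^\tau(\sigma_0+s)^{-1}ds\le C$. The result is the Volterra equation
\begin{equation}\label{volterra}
f(s)+\int_0^sk(s-s')f(s')\,ds'=g(s),\qquad k(s)=\frac1{N(\sigma_0+s)},\qquad0\le s\le\tau,
\end{equation}
where $g(s)=Y(\sigma_0+s,t_0)/I_*+O(\tau)+o(1)$. The function $g$ is bounded. By \eqref{tail},
\[
g(s)=1+O(\tau)+o(1)\qquad\text{for }\tau/2\le s\le\tau .
\]

\subsection{Solution of the equation}
The kernel $k$ is completely monotone. Hence its resolvent $\varrho$, defined by $\varrho+k*\varrho=k$, is nonnegative and satisfies $\int_0^\infty\varrho\le1$ \cite[Chapter 5, Theorem 3.1]{GLS}. In particular $\varrho\le k$, so $\int_{\tau/2}^\tau\varrho=o(1)$.

The solution of \eqref{volterra} is $f=g-\varrho*g$. Consequently
\[
f(\tau)=f_0(\tau)+O(\tau)+o(1),\qquad f_0(s):=1-\int_0^s\varrho .
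\]
The function $f_0$ takes values in $[0,1]$, oscillates by $o(1)$ on $[\tau/2,\tau]$, and solves $f_0+k*f_0=1$. We evaluate this equation at $\tau$, using
\[
\int_0^{\tau/2}k=\frac{1-\varepsilon}\varepsilon+o(1),\qquad\int_{\tau/2}^\tau k=o(1),
\]
and find $f_0(\tau)=\varepsilon+o(1)$.

The number $f(\tau)=Y(\sigma_0,t_*)/I_*$ does not depend on $\tau$, and $\tau$ is arbitrary. So it tends to $\varepsilon$ as $t_*\to\infty$. For $t_*\in\G$, \eqref{static} then gives $8\pi L_*\lambda^2(t_*)=(1+o(1))I_*$. The proof of Proposition \ref{point} is complete. \qed

\section{Inner theory}\label{sec:inner}

In this section we prove Proposition \ref{inner}. Fix a time, put the origin at $\xi$, and use the complex variable $z=x_1+ix_2$.

\subsection{An almost holomorphic quantity}
Let $\mathsf v=\frac1{2\pi}\log\frac1{|\cdot|}*u$ and $\mathsf T=\mathsf v_{zz}-\frac12\mathsf v_z^2$.

\begin{lemma}\label{T}
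For $\rho\le r_0$ we have $\|\mathsf T\|_{L^{3/2}(B_\rho)}\le C\rho^{1/3}(1+\sqrt\D)$.
\end{lemma}
\begin{proof}
From $\mathsf v_{z\bar z}=-u/4$ we get $\mathsf T_{\bar z}=-\frac14(u_z-u\mathsf v_z)$ in $\Omega$. Since $\nabla(v-\mathsf v)$ is bounded in $B_{3r_0}$,
\[
\|\mathsf T_{\bar z}\|_{L^1(B_{3r_0})}\le C(1+\sqrt\D).
\]
So the Cauchy transform $\mathsf T_1=\frac1{\pi z}*(\mathbf 1_{B_{3r_0}}\mathsf T_{\bar z})$ satisfies the claimed bound, and $\mathsf T-\mathsf T_1$ is holomorphic in $B_{3r_0}$.

Let $\varphi$ be a fixed smooth radial bump of radius $r_0$ and integral one, translated to any point of $B_{r_0}$. Then $|\int\mathsf v_{zz}\varphi|=|\int\mathsf v\varphi_{zz}|\le C$. Since $\mathsf v_z=-\frac1{4\pi z}*u$, partial fractions give, in complex notation,
\[
\int\mathsf v_z^2\varphi=\frac1{16\pi^2}\iint\frac{\Phi(x)-\Phi(y)}{x-y}\,uu,\qquad\Phi(x)=\int_{\R^2}\frac{\varphi(z)}{z-x}.
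\]
This is bounded because $\Phi$ is Lipschitz. By the mean value property, $|\mathsf T-\mathsf T_1|\le C(1+\sqrt\D)$ in $B_{r_0}$.
\end{proof}

\subsection{Proof of Proposition \ref{inner}}
Let $s=(V/8\pi)^{1/2}$ and $\delta=s(1+\sqrt\D)$. Set $\tilde u=s^2u(s\,\cdot)$ and $\tilde\lambda=\lambda/s\le1$. The probability measure $\mu=\tilde u\,dx/8\pi$ has second moment $1$, and its mean $\bar x$ satisfies $|\bar x|\le C\delta$ by \eqref{adm}. For the first estimate it suffices to prove
\begin{equation}\label{goal}
\int|\tilde u-U_{\tilde\lambda}|\,|x|\le C\min\{1,\delta^{1/24}\}.
\end{equation}
The left side is always bounded, so we may assume that $\delta$ is small. Put $\ell=\delta^{-1/4}$, so that $s\ell\le r_0$.

Consider
\[
w(x)=\exp\int\log|x-y|^2\,d\mu(y).
\]
It satisfies $\tilde u=2\Delta\log w$ and $w(0)=\tilde\lambda^2$. It is a constant multiple of $e^{-\mathsf v(sx)/2}$, and therefore
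\[
w_{zz}=-\tfrac12s^2\,\mathsf T(s\,\cdot)\,w .
\]
By Jensen's inequality,
\[
h:=|x|^2-2\bar x\cdot x+1-w\ge0 .
\]
The mean of $\log w$ on $\partial B_\rho$ is at least $\log\rho^2$, so the mean of $w$ there is at least $\rho^2$. Hence $h$ has mean at most $1$ on every circle centred at the origin.

Since $w\le C\ell^2$ in $B_\ell$, Lemma \ref{T} gives $\|w_{zz}\|_{L^{3/2}(B_\ell)}\le C\ell^{7/3}\delta$. As $w$ is real, $w_{zz}$ determines the traceless part of its Hessian. The identity $\partial_z(w_{z\bar z})=\partial_{\bar z}(w_{zz})$ and its conjugate bound $\nabla\Delta w$ in $W^{-1,3/2}(B_\ell)$. By Ne\v cas's inequality, $\Delta w$ is then within $C\ell^{7/3}\delta$ of a constant in $L^{3/2}(B_\ell)$. The Sobolev--Poincar\'e and Morrey inequalities provide $q\in\operatorname{span}\{1,x_1,x_2,|x|^2\}$ such that, on $B_\ell$,
\[
\|w-q\|_\infty+\|\nabla(w-q)\|_6+\|\nabla^2(w-q)\|_{3/2}\le C\ell^3\delta=C/\ell .
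\]
The absolute value of the polynomial $|x|^2-2\bar x\cdot x+1-q$ has bounded mean on $B_\ell$, because $h$ does. It follows that
\[
q=(1+O(\ell^{-2}))|x|^2+O(\ell^{-1})\cdot x+\tilde\lambda^2+O(\ell^{-1}).
\]

Let $\rho=\ell^{-1/6}=\delta^{1/24}$ and $w_0=|x|^2+\tilde\lambda^2$. On $B_{1/\rho}$ we have found
\[
\|w-w_0\|_\infty+\|\nabla(w-w_0)\|_2+\|\nabla^2(w-w_0)\|_1\le C\rho^{-2}/\ell .
\]
Since $|\nabla^i(1/w_0)|\le C|x|^{-2-i}$, the function $a=(w-w_0)/w_0$ satisfies, on the annulus $\{\rho<|x|<1/\rho\}$,
\[
\|a\|_\infty+\|\nabla a\|_2+\|\nabla^2a\|_1\le C\rho^{-4}/\ell=C\rho^2 .
\]
But $\tilde u-U_{\tilde\lambda}=2\Delta\log(1+a)$. So the annulus contributes at most $C\rho$ to \eqref{goal}. The disk $|x|<\rho$ contributes at most $16\pi\rho$. The region $|x|>1/\rho$ contributes at most $C\rho$, by the second moment of $\tilde u$ and the decay of $U_{\tilde\lambda}$. This proves \eqref{goal}.

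For the second estimate let $d=\lambda^{-1}\int|u-U_\lambda||x|$ and $\theta>0$. The integral of $|u-U_\lambda|$ outside $B_{\theta\lambda}$ is at most $d/\theta$, and $U_\lambda$ has mass at most $8\pi\theta^2$ inside. The two total masses are equal, so $\|u-U_\lambda\|_1\le2d/\theta+16\pi\theta^2$. Take $\theta=d^{1/3}$. \qed

\section{The outer problem}\label{sec:outer}

In this section we prove Proposition \ref{outer}. Write $W=W_\xi$ and $\LL=\LL_\xi$. All constants are uniform for $\xi\in\K$.

We use the following maximum principle. If $\phi$ is continuous on $\overline\Omega$ and $C^2$ away from $\xi$, with $\phi(\xi)=0$, $\LL\phi\le0$ and $\partial_\nu\phi\ge0$, then $\phi\ge0$. This follows from the strong maximum principle and Hopf's lemma.

\emph{A barrier.} Let $\gamma=1-\kappa/4$. Since $\log W$ is harmonic away from $\xi$,
\[
\LL W^{-\gamma}=-\gamma(1-\gamma)W^{-\gamma}|\nabla\log W|^2 .
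\]
By Hopf's lemma $\partial_\nu W^{-\gamma}\ge c$. The points where $|\nabla G(\cdot,\xi)|$ is small lie outside $B_{2r_0}(\xi)$, and at such points $\LL(-r^2)\le-2$. Hence, for small $\epsilon>0$, the function $\bar\phi=W^{-\gamma}-\epsilon(1-\chi)r^2$ satisfies
\[
cr^{4-\kappa}\le\bar\phi\le Cr^{4-\kappa},\qquad\LL\bar\phi\le-cr^{2-\kappa},\qquad\partial_\nu\bar\phi\ge0 .
\]

\emph{Existence and \eqref{flux}.} Solve $\LL\phi=f$ in $\Omega\setminus B_\rho(\xi)$, with $\phi=0$ on $\partial B_\rho(\xi)$ and $\partial_\nu\phi=0$ on $\partial\Omega$. These solutions are bounded by $C\bar\phi$. As $\rho\to0$, Schauder estimates on dyadic annuli and at the boundary yield a solution with $\|\phi\|_{2,4-\kappa}\le C$. It is unique by the maximum principle. The divergence theorem gives
\[
P_f(\rho)=-\int_{\partial B_\rho(\xi)}W\partial_r\phi .
\]
Since $W=r^{-4}(1+O(r))$ and $|\nabla\phi|\le Cr^{3-\kappa}$, we obtain \eqref{flux}.

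\emph{Proof of {\rm(a)}.} The equation and the upper bound hold by construction. By the choice of $r_0$ we have $\LL\psi_\xi\le-2$. The function $\vartheta=\chi r^2+(1-\chi)r_0^2$ satisfies $|\LL\vartheta|\le C$ and $\partial_\nu\vartheta=0$. So $\psi_\xi\ge c\vartheta$ by the maximum principle.

\emph{Proof of {\rm(b)}.} By \eqref{fxi}, $Wf_\xi=r^{-4}q_\xi+O(r^{-1})$, where
\[
q_\xi=-16\pi\,(x-\xi)\cdot\nabla_x^2H(\xi,\xi)(x-\xi).
\]
This polynomial is harmonic, so its circular means vanish. Hence $P_{f_\xi}(\rho)=-4A(\xi)+O(\rho)$ with
\[
A(\xi):=-\frac14\int_\Omega\big(Wf_\xi-\chi r^{-4}q_\xi\big),
\]
which is continuous in $\xi$. At a critical point $b=0$, and the divergence theorem gives
\[
P_{f_\xi}(\rho)=-4\int_{\Omega\setminus B_\rho}W+2\rho\int_{\partial B_\rho}W .
\]
At such a point $H(\cdot,\xi)-R(\xi)$ is harmonic and $O(r^2)$, so the last term equals $4\pi\rho^{-2}+O(\rho^2)$. Thus $A(\xi)$ agrees with \eqref{defA}. The expansion of $P_{\psi_\xi}$ follows from $W\psi_\xi=r^{-2}+O(r^{-1})$.

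\emph{Proof of {\rm(c)}.} For small $h$, the map $\Psi(x)=x+h\chi$ is a diffeomorphism of $\overline\Omega$. It is a translation on $B_{r_0}(\xi)$ and the identity near $\partial\Omega$. The coefficients of the pull-back of $\LL_{\xi+h}$ by $\Psi$ differ from those of $\LL_\xi$ by $O(|h|)$. In $B_{r_0}(\xi)$ only the first order coefficients differ.

Suppose that $\|\tilde f\|_{1,2}\le C$ relative to $\xi+h$, and that $|\tilde f\circ\Psi-f|\le C|h|r^2$. Then
\[
\big|\LL_\xi\big((\Sol_{\xi+h}\tilde f)\circ\Psi-\Sol_\xi f\big)\big|\le C|h|r^2,
\]
and the barrier bounds the difference of the two solutions by $C|h|r^{4-\kappa}$. We apply this first to $f_{\xi+h}$ and $f_\xi$, using \eqref{fxi}, and then to $\psi_{\xi+h}$ and $\psi_\xi$. This gives
\[
|\psi_{\xi+h}\circ\Psi-\psi_\xi|+|\phi_{\xi+h}\circ\Psi-\phi_\xi|\le C|h|r^{4-\kappa}.
\]
Finally, $(\nabla\psi_{\xi+h})\circ\Psi=2(x-\xi)+O(r^2)$ and $(\nabla\phi_{\xi+h})\circ\Psi=O(r^2)$. Taylor's formula at the point $\Psi(x)$ yields (c). \qed

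\end{document}
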